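\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\skp}[2]{\langle #1,\,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\calM}{\mathcal{M}}

\begin{document}
\title{Dynamical Scaling for Coagulation with Size-Dependent Mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the scaling hypothesis for Smoluchowski's coagulation equation with the diffusion kernels $x^{-\alpha}+y^{-\alpha}$ for every $\alpha>0$, and more generally with $k(x)+k(y)$ for any decreasing mobility $k$ that varies regularly with negative index. We classify the self-similar profiles and determine their domains of attraction. For given $\alpha$, all solutions of finite mass approach the same profile. For the discrete equation the convergence is uniform in the cluster size. For power-law mobilities and a large class of densities we obtain an algebraic rate in total variation.
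\par
The proof regards the number of clusters as a prescribed coupling weight. In terms of the harmonic renewal measure of the size distribution, the remaining problem has a comparison principle, a super-solution that does not depend on the weight, and a contraction property.
\end{abstract}

\section{Introduction}

Colloids, aerosols and atomic islands on crystal surfaces coarsen because clusters diffuse, meet and merge. One typically observes that the size distribution assumes a fixed shape when measured in units of a growing mean size. The corresponding assertion for Smoluchowski's mean-field equation is known as the \emph{scaling hypothesis}, and it is a central problem in the theory of coagulation. Surveys are given by Aldous \cite{A99} and Leyvraz \cite{Le03}.
\par
The hypothesis is well understood for the kernels $2$, $x+y$ and $xy$, which can be solved by Laplace transform. For these, Menon and Pego characterised the self-similar solutions and their domains of attraction \cite{MP04}, and proved uniform convergence \cite{MP05}. For large classes of other kernels, self-similar solutions are known to exist, both with finite mass \cite{FL05,EMR05} and with fat tails \cite{NTV16a}.
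\par
The literature on uniqueness and attraction is much smaller. Profiles of finite mass are unique for kernels close to a constant \cite{NTV16b,T21} and for $2(xy)^{-\alpha}$ \cite{L18}. A partial uniqueness result for $x^ay^b+x^by^a$ is given in \cite{CM11}. Convergence was proved by Ca\~nizo and Throm \cite{CT21} for small bounded perturbations of the constant kernel, while for the diagonal kernel it can fail \cite{LNV18}. The introduction of \cite{FK26} gives a recent account.
\par
Here we study the kernels
\begin{equation}\label{kernel}
K(x,y)=k(x)+k(y),\qquad\text{for instance}\quad k(x)=x^{-\alpha},\quad\alpha>0,
\end{equation}
where $k(x)$ is the mobility of a cluster of size $x$. For such a model Kandel \cite{K97} found a one-parameter family of scaling solutions and argued, without proof, that the dynamics selects the one at the edge of the physically admissible range. To our knowledge neither uniqueness of the profiles nor convergence has been established for any $\alpha>0$. We prove both for all $\alpha>0$, with no smallness condition on the kernel or the data.
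\par
Our strategy has parallels in the analysis of Fradkov's grain growth model by Henseler, Herrmann, Niethammer and Vel\'azquez \cite{HHNV08}. In that model a nonlocal weight multiplies a linear collision operator. The authors freeze the weight, split the operator into a diagonal loss and an order-preserving gain, and obtain a super-solution that is valid for every weight. Tightness estimates and a conservation law then control the weight itself. For \eqref{kernel} the collision operator remains quadratic after the weight has been frozen, and does not preserve the order of size distributions. Our main new step is to show that it preserves the order of their harmonic renewal measures.

\section{The model}\label{sec:model}

\subsection{Coagulation of diffusing clusters}

\paragraph*{Collision rates}
Two independent Brownian particles approach each other with the sum of their diffusion constants. If the dependence of the capture radius on the size can be neglected, their collision rate is therefore of the form \eqref{kernel}. This is the usual approximation in two dimensions, where the radius enters only through a logarithm. We refer to \cite{HR06} for a rigorous kinetic limit in the plane.

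\paragraph*{Evolution equation}
We describe the clusters by a non-negative measure $\nu_t$ on $(0,\infty)$. We write $\skp{\chi}{\nu}=\int\chi\dd\nu$, and $N(t)=\skp{1}{\nu_t}$ is the number of clusters. For the kernel \eqref{kernel}, Smoluchowski's equation reads
\begin{equation}\label{smol}
\partial_t\nu=(k\nu)*\nu-N\,k\nu-\skp{k}{\nu}\,\nu .
\end{equation}
The discrete equation is the special case $\nu_t=\sum_{n\ge1}c_n(t)\delta_n$.

\paragraph*{Coupling weight}
Integrating \eqref{smol} gives $\dot N=-\skp{k}{\nu}N$. The probability measure $p=\nu/N$ hence solves
\begin{equation}\label{weighted}
\partial_tp=N(t)\,Jp,\qquad Jp=(k\,p)*p-k\,p .
\end{equation}
Thus $N$ multiplies the collision operator, just as the coupling weight does in \cite{HHNV08}. If we regard $N$ as prescribed, it enters only through the clock
\begin{equation}\label{clock}
\tau(t)=\int_0^tN(r)\dd r .
\end{equation}
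This change of variables is classical for sum kernels, see \cite{Le03}.

\paragraph*{Notation}
For a signed measure $\mu$ on $(0,\infty)$ and $s\ge0$ we put
\[
\hat\mu(s)=\skp{e^{-sx}}{\mu},\qquad \norm{\mu}_s=\skp{e^{-sx}}{|\mu|},
\]
so that $\norm{\cdot}_0$ is the total variation. The image of $\mu$ under $x\mapsto ax$ is denoted by $D_a\mu$. Densities are identified with measures. Narrow convergence refers to bounded continuous test functions on $(0,\infty)$, and vague convergence to those with compact support.

\subsection{Qualitative properties of the model}

The computations in this subsection are formal and serve to explain the mechanism. They are justified in \S\ref{sec:proofs}.

\paragraph*{Harmonic renewal measure}
We replace $p$ by
\begin{equation}\label{harmonic}
m=\sum_{n\ge1}\frac{p^{*n}}{n},\qquad\text{that is}\qquad \hat m=-\log(1-\hat p).
\end{equation}
This measure is familiar from renewal theory \cite{GOT82,G86}. The same logarithm linearises min-driven clustering models \cite{GM03,MNP10}, which correspond formally to $\alpha=\infty$. It does not linearise \eqref{weighted}, but leads to
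\begin{equation}\label{gainloss}
\partial_\tau m=-k\,p=-k\,m+k\,G[m],\qquad G[m]=m-p .
\end{equation}

\paragraph*{Gain and loss}
The loss term in \eqref{gainloss} is diagonal. The derivative of the gain operator $G$ is the convolution with $p$, which preserves positivity and does not increase mass. We therefore expect a comparison principle and, as in \cite{CrT80}, a contraction in $\norm{\cdot/k}_0$.
\par
One cannot simply integrate this derivative along a segment, because the measures \eqref{harmonic} do not form a convex set. For example, the midpoint of those belonging to $\delta_1$ and $\delta_2$ corresponds to a signed measure $p$ with $p(\{3\})=-3/16$. We use a different path in \S\ref{sec:comparison}.

\paragraph*{Super-solution and scaling}
Since $G[m_0]\le m_0$, the initial state is a stationary super-solution whatever the weight is, and we have $p_\tau\le m_\tau\le m_0$. For regularly varying data, $m_0$ resembles $\rho\dd x/x$ on large scales. This measure is invariant under dilations. By the contraction property only one solution can emanate from it, and that solution is the self-similar one.

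\subsection{Statement of the main result}

\begin{problem}\label{problem}
Given $\nu_0\neq0$ with $\skp{1+k}{\nu_0}<\infty$, we seek a measurable family of non-negative measures $(\nu_t)_{t\ge0}$ such that $\skp{1+k}{\nu_t}$ is locally bounded and the time-integrated form of \eqref{smol} holds on every Borel set.
\end{problem}

\begin{assumption}\label{ass}
The mobility $k:(0,\infty)\to(0,\infty)$ is continuous and strictly decreasing. It varies regularly at infinity with index $-\alpha<0$, that is, $k(ax)/k(x)\to a^{-\alpha}$ as $x\to\infty$ for all $a>0$.
\end{assumption}

We suppose this throughout. By \cite[Theorem 2.1]{N99}, applied with the sublinear function $1+k$, Problem \ref{problem} has a global solution whenever $\skp{(1+k)^2}{\nu_0}<\infty$. This covers all discrete data with finite $N(0)$. Our results hold for every solution of Problem \ref{problem}. The first one identifies the profiles.

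\begin{theorem}\label{thm:profiles}
Let $k(x)=x^{-\alpha}$. For each $\rho\in(0,1]$ there exist a continuous probability density $F_\rho$ on $(0,\infty)$ and a constant $b_\rho>0$ with
\[
\skp{x^{-\alpha}}{F_\rho}=\rho/\alpha,\qquad 1-\hat F_\rho(s)\sim b_\rho s^\rho\quad\text{as }s\to0,
\]
such that
\begin{equation}\label{selfsim}
\nu_t=\sigma^{-\rho}D_\sigma F_\rho,\qquad \sigma^{\alpha+\rho}=\tfrac{\alpha+\rho}{\alpha}\,t,
\end{equation}
solves \eqref{smol} for $t>0$. Conversely, if a solution has the form $N(t)D_{S(t)}F$ with a continuous function $S$, then $F$ is a dilation of exactly one $F_\rho$.
\end{theorem}

In particular, $F_1$ is up to dilation the only profile with finite mass, and its mean is $b_1$. The domains of attraction are described in terms of
\[
\varphi_0(s)=\skp{1-e^{-sx}}{\nu_0}.
\]

\begin{theorem}\label{thm:main}
Let $k$ satisfy Assumption \ref{ass}, and let $\nu$ solve Problem \ref{problem}.
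\begin{enumerate}
\item Suppose that $\varphi_0$ varies regularly at $0$ with index $\rho\in(0,1]$, and define $S=S(t)$ for large $t$ by
\begin{equation}\label{defS}
t\,k(S)\,\varphi_0(1/S)=\frac{\alpha\,b_\rho}{\alpha+\rho}.
\end{equation}
Then, as $t\to\infty$,
\[
N(t)\sim\varphi_0(1/S)/b_\rho\qquad\text{and}\qquad N(t)^{-1}D_{1/S}\,\nu_t\to F_\rho\quad\text{narrowly.}
\]
\item Suppose that $N(t)^{-1}D_{1/S(t)}\nu_t$ converges narrowly to a probability measure $F$ for some continuous function $S>0$. Then $\varphi_0$ varies regularly at $0$ with an index $\rho\in(0,1]$, and $F$ is a dilation of $F_\rho$.
\end{enumerate}
\end{theorem}

If the mass $M=\skp{x}{\nu_0}$ is finite, then $\varphi_0(s)\sim Ms$. The first part then applies with $\rho=1$, which is the selection principle mentioned in the introduction. In this case we can say more.

\begin{theorem}\label{thm:strong}
Let $M<\infty$, and define $S=S(t)$ for large $t$ by $S/k(S)=(1+\alpha)Mt/(\alpha b_1)$.
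\begin{enumerate}
\item If $\nu_0$ is carried by the positive integers and its support has greatest common divisor $1$, then
\[
\sup_{n\ge1}\ \frac nS\,\Big|\frac{b_1S^2}{M}\,c_n(t)-F_1\Big(\frac nS\Big)\Big|\to0\qquad\text{as }t\to\infty .
\]
\item If $k(x)=x^{-\alpha}$, and $\nu_0$ has a density with $\skp{x^{1+\alpha}}{\nu_0}<\infty$, then
\[
\Big\|\frac{b_1S}{M}\,D_{1/S}\,\nu_t-F_1\Big\|_0=O\big(t^{-\alpha/(1+\alpha)}\big)\qquad\text{as }t\to\infty .
\]
\end{enumerate}
\end{theorem}

The proofs occupy \S\ref{sec:proofs}. In \S\ref{sec:reduced} we derive \eqref{gainloss} for the given solution. In \S\ref{sec:comparison} we show that the gain operator is monotone, first for measures that vanish near the origin and then in general. This yields the comparison principle.
\par
The super-solution gives the tightness estimates of \S\ref{sec:tight}. In \S\ref{sec:limit} we pass to the scaling limit, identify it by contraction, and recover the coupling weight. This proves Theorems \ref{thm:profiles} and \ref{thm:main}. Theorem \ref{thm:strong} is proved in \S\ref{sec:strong}.

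\subsection{Further considerations}

\paragraph*{Rates of convergence}
We do not claim that the exponent in Theorem \ref{thm:strong} is optimal. It is the rate at which a shift of the clock $\tau$ is forgotten, and this effect should cancel to leading order in the original time. For discrete data we prove no rate.

\paragraph*{Other kernels}
The proof uses the sum form \eqref{kernel} in an essential way. It also needs $\alpha>0$, which makes the contracting norm decay under the self-similar rescaling.

\section{Proof of the main result}\label{sec:proofs}

We use the following standard facts on regular variation: locally uniform convergence, Potter's bounds, Karamata's integral theorem, asymptotic inversion and the monotone density theorem \cite[Theorems 1.2.1, 1.5.6, 1.5.11, 1.5.12, 1.7.2]{BGT87}. We also use that pointwise convergence of Laplace transforms of non-negative measures implies vague convergence \cite[Vol.~II, XIII.1]{F}. The letter $C$ denotes constants that depend only on $k$ and $\nu_0$.

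\subsection{The reduced system}\label{sec:reduced}

Let $\calM$ be the space of signed measures on $(0,\infty)$ with $\norm{m}_s<\infty$ for all $s>0$. Each of these norms is submultiplicative under convolution. The maps
\[
G[m]=\sum_{n\ge2}\frac{(-m)^{*n}}{n!},\qquad P[m]=m-G[m]
\]
are therefore continuous with respect to each of them, and $P[m]$ has the Laplace transform $1-e^{-\hat m}$.

\begin{definition}
A state $m\in\calM$ is called \emph{admissible} if $p=P[m]$ is non-negative.
\end{definition}

In this case $\hat p(s)<1$ for all $s>0$, so $p$ has mass at most one and $m$ is given by \eqref{harmonic}. Conversely, \eqref{harmonic} defines an admissible state for every probability measure $p$ on $(0,\infty)$.

\begin{remark}\label{rem:basic}
Let $m$ be admissible, $p=P[m]$, and $\varrho(s)=\skp{sx\,e^{-sx}}{m}$. For all $a,s>0$ we have
\begin{gather}
0\le p\le m,\qquad m(0,a]\le-\log\big(1-p(0,a]\big),\label{basic1}\\
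x\,p=x\,m-(x\,m)*p,\label{basic2}\\
\varrho(s)=\frac{-s\,\hat p'(s)}{1-\hat p(s)}\le1,\qquad \skp{x\ind_{(0,a]}}{m}\le e\,a.\label{basic3}
\end{gather}
\end{remark}
\begin{proof}
The series \eqref{harmonic} gives \eqref{basic1}, since $p^{*n}(0,a]\le p(0,a]^n$. Differentiating $1-\hat p=e^{-\hat m}$ yields \eqref{basic2} and the formula for $\varrho$. The bound $\varrho\le1$ follows from $ye^{-y}\le1-e^{-y}$, and the choice $s=1/a$ gives the last estimate.
\end{proof}

\begin{definition}
A \emph{reduced solution} on an interval is a measurable family of probability measures $p_\tau$ whose states $m_\tau$ from \eqref{harmonic} satisfy
\begin{equation}\label{reduced}
m_{\tau'}=m_\tau-\int_\tau^{\tau'}k\,p_r\dd r\qquad\text{for }\tau<\tau'.
\end{equation}
\end{definition}

From now on we index $p=\nu/N$ and $N$ by the clock \eqref{clock}.

\begin{lemma}\label{lem:reduced}
Let $\nu$ solve Problem \ref{problem}. Then $\tau(t)$ increases to infinity, $p$ is a reduced solution on $[0,\infty)$, and $p_\tau(0,a]$ is non-increasing in $\tau$ for each $a$. Moreover,
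\begin{equation}\label{weight}
N(\tau)=N(0)\exp\big(-\norm{m_0-m_\tau}_0\big),\qquad N(\tau)\skp{x}{p_\tau}=\skp{x}{\nu_0}.
\end{equation}
\end{lemma}
\begin{proof}
The function $N$ is positive and locally Lipschitz continuous, so \eqref{weighted} holds and $\partial_\tau p=Jp$. Since $(Jp)(0,a]\le0$, we obtain the monotonicity. The Laplace transform gives $\partial_\tau\hat p=-(1-\hat p)\,\widehat{kp}$, which is \eqref{reduced}.
\par
The first identity in \eqref{weight} follows from $\partial_\tau N=-\skp{k}{p}N$ and \eqref{reduced}. For the second one we let $s\to0$ in $(1-\hat p_\tau)/(1-\hat p_0)=\exp(\hat m_0-\hat m_\tau)$. Finally, $\norm{m_0-m_\tau}_0\le m_0(0,1]+\tau k(1)$. If $\tau(t)$ were bounded, $N$ would thus be bounded from below, contradicting \eqref{clock}.
\end{proof}

\subsection{Comparison principle for prescribed coupling weight}\label{sec:comparison}

\subsubsection*{Monotonicity of the gain operator}

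We first describe a way of decreasing a state without leaving the admissible set.

\begin{lemma}\label{lem:removal}
Let $m$ be admissible, $p=P[m]$, and $0\le\eta\le p$. Then $m-\eta$ is admissible, and for all $s>0$ we have
\[
G[m-\eta]\le G[m],\qquad \norm{G[m]-G[m-\eta]}_s\le\hat p(s)\norm{\eta}_s .
\]
\end{lemma}
\begin{proof}
For $0\le\theta\le1$ let $p^\theta=P[m-\theta\eta]$, so that $\partial_\theta p^\theta=-\eta+\eta*p^\theta$. The measure
\[
q^\theta=G[m]-G[m-\theta\eta]=p^\theta-(p-\theta\eta)
\]
vanishes at $\theta=0$ and solves
\[
\partial_\theta q^\theta=\eta*p^\theta=\eta*q^\theta+\eta*(p-\theta\eta).
\]
The source term is non-negative, so Duhamel's formula gives $q^\theta\ge0$, and hence $p^\theta\ge0$. The estimate follows from $q^1=\eta*\int_0^1p^\theta\dd\theta$ and $\hat p^\theta(s)\le\hat p(s)$.
\end{proof}

Two admissible states can be lowered to their minimum by such steps, provided that we treat the small sizes first.

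\begin{lemma}\label{lem:gain}
Let $m^1$ and $m^2$ be admissible, and $p^i=P[m^i]$. Then, for all $s>0$,
\[
\norm{(G[m^1]-G[m^2])_+}_s\le\hat p^1(s)\,\norm{(m^1-m^2)_+}_s .
\]
\end{lemma}
\begin{proof}
Suppose first that both states vanish on $(0,\eps]$. Let $\mu=m^1\wedge m^2$, and let $\mu^i_j$ agree with $\mu$ on $(0,j\eps]$ and with $m^i$ on $(j\eps,\infty)$. We claim that for all $j\ge1$ and both $i=1,2$ the state $\mu_j^i$ is admissible with
\begin{equation}\label{induction}
G[\mu^i_j]\le G[m^i],\qquad\norm{G[m^i]-G[\mu_j^i]}_s\le\hat p^i(s)\norm{m^i-\mu^i_j}_s .
\end{equation}
For $j=1$ there is nothing to prove. Assume the claim for some $j$, and let $I=(j\eps,(j+1)\eps]$.
\par
Each term in the series for $G$ has at least two factors, all carried by $(\eps,\infty)$. The restriction of $G$ to $I$ therefore depends only on the restriction of its argument to $(0,j\eps]$. On $I$ we thus have
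\[
G[\mu]=G[\mu^i_j]\le G[m^i]\le m^i\qquad\text{for both }i,
\]
and hence $G[\mu]\le\mu$. Consequently, on $I$,
\[
P[\mu_j^i]=m^i-G[\mu]\ge m^i-\mu .
\]
So Lemma \ref{lem:removal} applies to $\mu^i_j$ and $\eta=\ind_I(m^i-\mu)$. We have $\mu^i_j-\eta=\mu^i_{j+1}$, and the Laplace transform of $P[\mu^i_j]$ is at most $\hat p^i$ because $\mu^i_j\le m^i$. This proves the claim for $j+1$.
\par
Letting $j\to\infty$ we obtain \eqref{induction} with $\mu$ in place of $\mu^i_j$. The assertion follows, since $G[m^1]-G[m^2]\le G[m^1]-G[\mu]$ and $m^1-\mu=(m^1-m^2)_+$.
\par
For general states it suffices, by continuity of $G$, to show that $\ind_{(\eps,\infty)}m$ is admissible whenever $m$ is. Define
\[
m_{(0)}=m,\qquad m_{(n+1)}=m_{(n)}-\ind_{(0,\eps]}P[m_{(n)}].
\]
These states are admissible by Lemma \ref{lem:removal}, hence non-negative, and they agree with $m$ on $(\eps,\infty)$. The removed masses $P[m_{(n)}](0,\eps]$ have a sum bounded by $m(0,\eps]<\infty$, so they tend to zero. By \eqref{basic1} we get $m_{(n)}(0,\eps]\to0$. Thus $m_{(n)}\to\ind_{(\eps,\infty)}m$ in every norm $\norm{\cdot}_s$, and the limit is admissible.
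\end{proof}

\subsubsection*{Comparison and contraction}

\begin{corollary}\label{cor:contraction}
Let $p^1$ and $p^2$ be reduced solutions with the same mobility, and $\Delta=m^1-m^2$. For all $s>0$ and $\tau<\tau'$ we have
\begin{equation}\label{contraction}
\norm{(\Delta_{\tau'})_+/k}_s+\int_\tau^{\tau'}\big(1-\hat p^1_r(s)\big)\norm{(\Delta_r)_+}_s\dd r\le\norm{(\Delta_\tau)_+/k}_s .
\end{equation}
In particular, the order of states is preserved and $\norm{\Delta_\tau/k}_s$ is non-increasing.
\end{corollary}
\begin{proof}
The function $1/k$ is increasing and grows at most polynomially, so $\omega=\Delta/k$ takes values in $\calM$. By \eqref{reduced} the states $m^i_\tau$ are continuous in $\tau$ with respect to $\norm{\cdot}_s$, and hence so are the measures $p^i_\tau=P[m^i_\tau]$. Thus $\omega$ is continuously differentiable with
\[
\partial_\tau\omega=p^2-p^1=-k\,\omega+G[m^1]-G[m^2].
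\]
For $h\downarrow0$ this means
\[
(1+hk)\,\omega_\tau=\omega_{\tau-h}+h\big(G[m^1_\tau]-G[m^2_\tau]\big)+o(h).
\]
We take positive parts and apply Lemma \ref{lem:gain}. The Lipschitz function $y(\tau)=\norm{(\omega_\tau)_+}_s$ then satisfies
\[
y(\tau)+h\norm{(\Delta_\tau)_+}_s\le y(\tau-h)+h\,\hat p^1_\tau(s)\norm{(\Delta_\tau)_+}_s+o(h),
\]
and \eqref{contraction} follows by integration. For the last assertion we exchange the two solutions and add.
\end{proof}

Together with \eqref{weight}, this also shows that Problem \ref{problem} has at most one solution.

\subsection{Tightness estimates}\label{sec:tight}

The super-solution $m_0$ controls both ends of the size distribution.

\begin{lemma}\label{lem:tight}
Let $\nu$ solve Problem \ref{problem}. For all $\tau>0$ we have
\begin{align}
p_\tau(0,a]&\le\frac{C}{\tau\,k(a)}&&\text{for }a\ge1,\label{tight1}\\
(m_0-m_\tau)(a,\infty)&\le\tau\,k(a)&&\text{for }a>0.\label{tight2}
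\end{align}
\end{lemma}
\begin{proof}
Estimate \eqref{tight2} follows from \eqref{reduced} as $k$ is decreasing. By the monotonicity in Lemma \ref{lem:reduced} and by \eqref{reduced},
\[
\tau\,p_\tau(0,a]\le\int_0^\tau p_r(0,a]\dd r\le\skp{\ind_{(0,a]}/k}{m_0}.
\]
From \eqref{basic3} we know that $m_0(y/2,y]\le2e$ for all $y$. Potter's bounds give $k(a)/k(y)\le C(y/a)^{\alpha/2}$ for $1\le y\le a$. We sum over those $y=2^{-j}a$ that are at least $1$, and bound the remainder by $m_0(0,1]/k(1)\le C/k(a)$. This yields \eqref{tight1}.
\end{proof}

\subsection{Passage to the scaling limit}\label{sec:limit}

\subsubsection*{Uniqueness of the limit}

\begin{definition}
An \emph{entrance solution} of index $\rho$ is a reduced solution $p^*$ on $(0,\infty)$ for the mobility $x^{-\alpha}$ whose states satisfy
\begin{equation}\label{entrance}
m^*_\tau=\rho\,\frac{\mathrm{d}x}{x}-\int_0^\tau x^{-\alpha}p^*_r\dd r .
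\end{equation}
\end{definition}

\begin{lemma}\label{lem:unique}
For each $\rho$ there is at most one entrance solution. It has the form $p^*_\tau=D_{\tau^{1/\alpha}}p^*_1$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the difference of the states of two entrance solutions. For $0<\tau_0<\tau$, Corollary \ref{cor:contraction} and \eqref{entrance} give
\[
\norm{x^\alpha\Delta_\tau}_s\le\norm{x^\alpha\Delta_{\tau_0}}_s\le2\tau_0 ,
\]
so $\Delta=0$. Dilations commute with convolutions and leave $\mathrm{d}x/x$ invariant. Therefore $D_{1/a}\,p^*_{a^\alpha\tau}$ is an entrance solution for every $a>0$, and must coincide with $p^*_\tau$.
\end{proof}

\subsubsection*{Convergence of rescaled solutions}

For large $T$ define $\sigma=\sigma(T)$ by $Tk(\sigma)=1$, and set
\[
k^T(x)=Tk(\sigma x),\qquad p^T_\tau=D_{1/\sigma}\,p_{T\tau},\qquad m^T_\tau=D_{1/\sigma}\,m_{T\tau}.
\]
Then $p^T$ is a reduced solution for the mobility $k^T$. As $T\to\infty$ we have $\sigma\to\infty$ and $k^T(x)\to x^{-\alpha}$ locally uniformly in $(0,\infty)$.
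\par
Let $\varrho_\tau$ be the function from Remark \ref{rem:basic} that belongs to $m_\tau$. We have $\varrho_0(s)=s\varphi_0'(s)/\varphi_0(s)$, and $\varphi_0'$ is monotone. Hence $\varphi_0$ varies regularly with index $\rho>0$ if and only if $\varrho_0(s)\to\rho$ as $s\to0$.

\begin{lemma}\label{lem:limit}
Suppose that $\varphi_0$ varies regularly with index $\rho\in(0,1]$. Then the entrance solution $p^*$ of index $\rho$ exists. As $T\to\infty$ we have $m_0^T\to\rho\dd x/x$ vaguely, and for each $\tau>0$ we have $p^T_\tau\to p^*_\tau$ narrowly and $m^T_\tau\to m^*_\tau$ vaguely.
\end{lemma}
\begin{proof}
The Laplace transform of $x\,m_0^T$ is $\varrho_0(s/\sigma)/s$, which tends to $\rho/s$. This gives the convergence of $m_0^T$. From \eqref{tight1} we infer that
\begin{equation}\label{small}
\limsup_{T\to\infty}p^T_\tau(0,\eps]\le C\eps^\alpha/\tau ,
\end{equation}
and from \eqref{tight2} that, for $0<s<1$,
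\[
\liminf_{T\to\infty}\hat m^T_\tau(s)\ge e^{-1}\liminf_{T\to\infty}m^T_\tau(1,1/s]\ge e^{-1}\big(\rho\log(1/s)-\tau\big).
\]
Since $1-\hat p^T_\tau=\exp(-\hat m^T_\tau)$, no mass escapes to infinity either. Thus $p^T_\tau$ is tight in $(0,\infty)$ along every sequence $T\to\infty$.
\par
For $0<\tau_0\le\tau<\tau'$ and $s,\eps>0$ we have
\[
0\le\hat m^T_\tau(s)-\hat m^T_{\tau'}(s)\le m^T_{\tau_0}(0,\eps]+(\tau'-\tau)\,k^T(\eps).
\]
By \eqref{basic1} and \eqref{small}, the upper limit of the first term on the right tends to zero with $\eps$. A subsequence along which $p^T_\tau$ converges narrowly for all rational $\tau>0$ therefore does so for all $\tau>0$. Denote the limit by $p^*_\tau$.
\par
The Laplace transforms of $m^T_\tau$ converge to $-\log(1-\hat p^*_\tau)$, so $m^T_\tau\to m^*_\tau$ vaguely. We test
\[
m^T_\tau=m^T_0-\int_0^\tau k^Tp^T_r\dd r
\]
with a continuous function of compact support, and obtain \eqref{entrance} by dominated convergence. By Lemma \ref{lem:unique} the limit does not depend on the subsequence.
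\end{proof}

The lemma applies to the discrete data with $\varphi_0(s)=(1-e^{-s})^\rho$. Entrance solutions thus exist for all $\rho\in(0,1]$, and we define
\[
F_\rho=p^*_1,\qquad \Lambda=\rho\dd x/x-m^*_1,\qquad b_\rho=\big(1-\hat F_\rho(1)\big)\exp\skp{1-e^{-x}}{\Lambda}.
\]
The constant $b_\rho$ is finite because $0\le\Lambda\le\rho\dd x/x$ and $\Lambda(1,\infty)\le1$.

\begin{lemma}\label{lem:profile}
The measure $F_\rho$ has the properties asserted in the first part of Theorem \ref{thm:profiles}. Moreover, $x\,m^*_\tau$ has a density $u^*_\tau(x)\in[0,\rho]$ that is continuous in $(x,\tau)\in(0,\infty)^2$ and satisfies
\begin{equation}\label{duhamel}
u^*_\tau(x)=\rho\,e^{-\tau x^{-\alpha}}+\int_0^\tau x^{-\alpha}e^{-(\tau-r)x^{-\alpha}}(u^*_r*p^*_r)(x)\dd r .
\end{equation}
\end{lemma}
\begin{proof}
Since $p^*_\tau\le m^*_\tau\le\rho\dd x/x$, both measures have densities, and $u^*_\tau(x)=u^*_1(x\tau^{-1/\alpha})$. Inserting \eqref{basic2} into \eqref{entrance} gives $\partial_\tau u^*=x^{-\alpha}(u^**p^*-u^*)$ with initial value $\rho$. Hence \eqref{duhamel} holds almost everywhere. The convolution of a bounded and an integrable function is continuous, so the right hand side of \eqref{duhamel} provides a continuous version of $u^*$. Then $xF_\rho=u^*_1-u^*_1*F_\rho$ is continuous as well.
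\par
Frullani's integral yields
\[
1-\hat F_\rho(s)=\big(1-\hat F_\rho(1)\big)\,s^\rho\exp\skp{e^{-sx}-e^{-x}}{\Lambda}\sim b_\rho s^\rho\qquad\text{as }s\to0 .
\]
For $\tau<\tau'$ we deduce that
\begin{equation}\label{speed}
\norm{m^*_\tau-m^*_{\tau'}}_0=\lim_{s\to0}\log\frac{1-\hat p^*_{\tau'}(s)}{1-\hat p^*_\tau(s)}=\frac\rho\alpha\log\frac{\tau'}{\tau}.
\end{equation}
By \eqref{reduced} and self-similarity the left hand side equals $\skp{x^{-\alpha}}{F_\rho}\log(\tau'/\tau)$, so $\skp{x^{-\alpha}}{F_\rho}=\rho/\alpha$. We can now reverse the computation in Lemma \ref{lem:reduced}. It shows that $\partial_\tau p^*=Jp^*$, and that $\nu=Np^*$ with $N=\tau^{-\rho/\alpha}$ and $\mathrm{d}t=\mathrm{d}\tau/N$ solves \eqref{smol}. This is \eqref{selfsim} with $\sigma=\tau^{1/\alpha}$.
\end{proof}

\subsubsection*{Recovery of the coupling weight}

\begin{proof}[Proof of Theorem \ref{thm:main}, first part]
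Let $\Lambda^T=m_0^T-m_1^T$. In \eqref{weight} we split the exponent as $\norm{\Lambda^T}_0=\hat\Lambda^T(1)+\skp{1-e^{-x}}{\Lambda^T}$. Since $N(0)(1-\hat p_0^T(1))=\varphi_0(1/\sigma)$, we find
\[
\frac{\varphi_0(1/\sigma)}{N(T)}=\big(1-\hat p^T_1(1)\big)\exp\skp{1-e^{-x}}{\Lambda^T}.
\]
By Lemma \ref{lem:limit}, $\Lambda^T\to\Lambda$ vaguely. The interval $(0,\eps]$ contributes at most $e\,\eps$ to the last integral by \eqref{basic3}. The interval $(L,\infty)$ contributes at most $k^T(L)\to L^{-\alpha}$ by \eqref{tight2}. Hence the right hand side converges to $b_\rho$.
\par
The function $\sigma(T)$ varies regularly with index $1/\alpha$, and so $1/N(T)$ does with index $\rho/\alpha$. Karamata's theorem gives
\[
t=\int_0^T\frac{\mathrm{d}\tau}{N(\tau)}\sim\frac{\alpha}{\alpha+\rho}\,\frac{T}{N(T)}\sim\frac{\alpha\,b_\rho}{\alpha+\rho}\,\frac1{k(\sigma)\varphi_0(1/\sigma)} .
\]
The function $k(x)\varphi_0(1/x)$ is strictly decreasing and varies regularly with negative index. Comparison with \eqref{defS} therefore shows that $\sigma\sim S(t)$. The assertion now follows from $p^T_1\to F_\rho$.
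\end{proof}

\subsubsection*{Necessity of regular variation}

\begin{proof}[Proof of Theorem \ref{thm:main}, second part]
We regard $S$ as a function of $\tau$. By \eqref{tight1} we have $p_\tau(0,a]\to0$ for each $a$, so $S\to\infty$. Choose $L$ with $F(0,L)>1/2$. For large $\tau$, \eqref{tight1} gives $\tau k(LS)\le2C$, and hence $\tau k(S)\le C'$ for some constant $C'$.
\par
Fix $0<\xi<1$ and put $s=\xi/S$. We split the following integral at $a=S/\sqrt\xi$, and use \eqref{basic3} and \eqref{tight2} to obtain
\[
0\le\varrho_0(s)-\varrho_\tau(s)=\skp{sx\,e^{-sx}}{m_0-m_\tau}\le e\sqrt\xi+C'\,\frac{k(S/\sqrt\xi)}{k(S)} .
\]
As $\tau\to\infty$ we have
\[
\varrho_\tau(\xi/S)\to\varrho_F(\xi):=\frac{-\xi\hat F'(\xi)}{1-\hat F(\xi)}>0 .
\]
Since $S$ is continuous, $\xi/S$ runs through all small positive numbers. All cluster values of $\varrho_0$ at $0$ therefore lie in the interval
\[
\big[\varrho_F(\xi),\ \varrho_F(\xi)+e\sqrt\xi+C'\xi^{\alpha/2}\big].
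\]
Its length tends to zero with $\xi$. Thus $\varrho_0$ has a limit $\rho$, and $0<\varrho_F(1/2)\le\rho\le1$.
\par
By Lemma \ref{lem:limit}, $D_{1/\sigma(\tau)}p_\tau\to F_\rho$. As both $F$ and $F_\rho$ are probability measures on $(0,\infty)$, the ratio $S/\sigma$ stays in a compact subset of $(0,\infty)$. Passing to a convergent subsequence, we see that $F$ is a dilation of $F_\rho$.
\end{proof}

Applied to a solution of the form $N(t)D_{S(t)}F$, this result shows that $F$ is a dilation of some $F_\rho$. The index $\rho$ is determined by the behaviour of $\hat F$ at $0$. Together with Lemma \ref{lem:profile}, this proves Theorem \ref{thm:profiles}.

\subsection{Convergence in strong norms}\label{sec:strong}

In this subsection $M<\infty$ and $\rho=1$. The function $S$ from Theorem \ref{thm:strong} is asymptotic to the one from \eqref{defS}. Hence $S\sim\sigma(T)$ and $N\sim M/(b_1S)$, where $T=\tau(t)$.

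\subsubsection*{Uniform convergence for the discrete equation}

\begin{proof}[Proof of Theorem \ref{thm:strong}, first part]
Write $p_n(\tau)=p_\tau(\{n\})$ and $u_n(\tau)=n\,m_\tau(\{n\})$. By \eqref{basic2} and \eqref{reduced},
\begin{equation}\label{discrete}
n\,p_n=u_n-(u*p)_n,\qquad\partial_\tau u_n=k(n)\big((u*p)_n-u_n\big).
\end{equation}
The first identity gives $u_n(0)=\sum_jj\,p_j(0)\,U_{n-j}$, where $U_n=\sum_{i\ge0}p_0^{*i}(\{n\})\le1$. The renewal theorem for aperiodic distributions \cite[Vol.~I, XIII.11]{F} states that $U_n\to1/\skp{x}{p_0}$. Consequently $u_n(0)\to1$, and $0\le u_n(\tau)\le u_n(0)\le C$.
\par
\emph{Sizes of order $\sigma$.} For $x,\tau>0$ define the bounded Borel function
\[
w_\tau(x)=\limsup_{T\to\infty,\ n/\sigma\to x}|u_n(T\tau)-u^*_\tau(x)| .
\]
Fix $r>0$ and sequences with $T\to\infty$ and $n/\sigma\to x$. By Lemma \ref{lem:limit} there are random variables with laws $p^T_r$ that converge almost surely to one with law $p^*_r$. The latter has no atom at $x$, so Fatou's lemma yields
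\begin{equation}\label{fatou}
\limsup|(u*p)_n(Tr)-(u^*_r*p^*_r)(x)|\le(w_r*p^*_r)(x).
\end{equation}
We apply Duhamel's formula to \eqref{discrete} and subtract \eqref{duhamel}. Using $Tk(n)\to x^{-\alpha}$, $u_n(0)\to1$ and Fatou's lemma once more, we get
\[
w_\tau(x)\le W_\tau(x):=\int_0^\tau x^{-\alpha}e^{-(\tau-r)x^{-\alpha}}(w_r*p^*_r)(x)\dd r .
\]
The function $W$ is bounded and satisfies $x^\alpha W_\tau=\int_0^\tau(w_r*p_r^*-W_r)\dd r$. Therefore
\[
\norm{x^\alpha W_\tau}_1=\int_0^\tau\big(\hat p^*_r(1)\norm{w_r}_1-\norm{W_r}_1\big)\dd r\le0 .
\]
So each $w_r$ vanishes almost everywhere. As $p^*_r$ has a density, $w_r*p^*_r$ vanishes identically, and hence so do $W$ and $w$. From \eqref{discrete} and \eqref{fatou} we conclude that $n\,p_n(T)\to xF_1(x)$ whenever $n/\sigma\to x\in(0,\infty)$.
\par
\emph{Large sizes.} If $n/\sigma\to\infty$, then $|u_n(T)-u_n(0)|\le CTk(n)\to0$, so $u_n(T)\to1$. By tightness of $p^T_1$ we also have $(u*p)_n(T)\to1$. Thus $n\,p_n(T)\to0$.
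\par
\emph{Small sizes.} If $n/\sigma\to0$, then $Tk(n)\to\infty$. Duhamel's formula on $[T/2,T]$, the monotonicity in Lemma \ref{lem:reduced} and \eqref{small} give
\[
n\,p_n(T)\le u_n(T)\le Ce^{-Tk(n)/2}+C\,p_{T/2}(0,n]\to0 .
\]
The last two arguments also apply to $u^*$, and show that $xF_1(x)\to0$ as $x\to\infty$ and as $x\to0$. Altogether,
\[
\sup_n\big|n\,p_n(T)-(n/\sigma)F_1(n/\sigma)\big|\to0 .
\]
The function $xF_1(x)$ is bounded and uniformly continuous in $\log x$. We may therefore replace $\sigma$ by $S$, and $p_n=c_n/N$ by $b_1Sc_n/M$.
\end{proof}

\subsubsection*{Rate of convergence}

Now let $k(x)=x^{-\alpha}$, and let $\nu_0$ have a density with a finite moment of order $1+\alpha$. We first check that $m_0$ has finite distance from $\mathrm{d}x/x$, by a Banach algebra argument of the kind used in \cite{G86}.

\begin{remark}\label{rem:wiener}
We have $E:=\norm{x^\alpha(m_0-\mathrm{d}x/x)}_0<\infty$.
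\end{remark}
\begin{proof}
Let $\mathcal{A}$ be the convolution algebra $L^1\big((0,\infty),(1+x)^\alpha\dd x\big)$. By Gelfand's theorem \cite[Ch.~2, Theorem 4.3]{GLS90}, an element $\delta_0+g$ with $g\in\mathcal A$ has an inverse in $\delta_0+\mathcal A$ provided that $1+\hat g(s)\neq0$ for $\operatorname{Re}s\ge0$.
\par
Let $g$ be the tail function $x\mapsto p_0(x,\infty)$ minus the density of $p_0$. Then $g\in\mathcal A$, and for $0\le\theta\le1$ we have
\[
1+\theta\hat g(s)=\frac{1+s}{s}\big(1-\hat q_\theta(s)\big),\qquad q_\theta=\theta p_0+(1-\theta)e^{-x}\dd x .
\]
At $s=0$ this is the mean of $q_\theta$. It has no other zero with $\operatorname{Re}s\ge0$ because $q_\theta$ has a density. Since inversion is continuous,
\[
\ell=\int_0^1g*(\delta_0+\theta g)^{-1}\dd\theta
\]
belongs to $\mathcal A$, and $\hat\ell(s)=\log(1+\hat g(s))$ for $s>0$. It follows that $\hat m_0=\log(1+1/s)-\hat\ell$. This means $m_0=(1-e^{-x})\dd x/x-\ell$, and the claim follows.
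\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}, second part]
Let $\Delta=m-m^*$. By \eqref{reduced} and \eqref{entrance} we have $\norm{x^\alpha\Delta_{\tau_0}}_0\le E+2\tau_0$. We add \eqref{contraction} to its counterpart for $-\Delta$ and let $\tau_0\to0$. For all $s>0$ and $0<\tau<\tau'$ this gives
\begin{equation}\label{dissipation}
\norm{x^\alpha\Delta_{\tau'}}_s+\int_\tau^{\tau'}\kappa_r(s)\norm{\Delta_r}_s\dd r\le\norm{x^\alpha\Delta_\tau}_s\le E,
\end{equation}
where $\kappa_r=1-\max\{\hat p_r,\hat p_r^*\}$. The function $x^{-\alpha}$ is a constant multiple of $\int_0^\infty s^{\alpha-1}e^{-sx}\dd s$. Integrating the first inequality in \eqref{dissipation} against $s^{\alpha-1}\dd s$, we thus see that $\norm{\Delta_\tau}_0$ is non-increasing.
\par
Now let $s=T^{-1/\alpha}$ and $T/2\le r\le T$. We have $\kappa_r(s)\ge\kappa_{T/2}(s)$, which has a positive limit as $T\to\infty$ by Lemma \ref{lem:limit}. Splitting at $x=1/s$ gives $\norm{\Delta_r}_0\le e\norm{\Delta_r}_s+E/T$. Hence \eqref{dissipation} implies, for large $T$,
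\[
\frac T2\norm{\Delta_T}_0\le\int_{T/2}^T\norm{\Delta_r}_0\dd r\le C .
\]
By Lemma \ref{lem:gain} we obtain $\norm{p_T-p^*_T}_0\le2\norm{\Delta_T}_0=O(1/T)$.
\par
It remains to return to the original time. Letting $s\to0$ in $(1-\hat p_T)/(1-\hat p_T^*)=\exp(-\hat\Delta_T)$ and using the conservation of mass \eqref{weight}, we find
\[
\frac{M}{N(T)}=\skp{x}{p_T}=b_1T^{1/\alpha}\big(1+O(1/T)\big).
\]
Integration of $\mathrm{d}t=\mathrm{d}\tau/N$ gives
\[
t=\frac{\alpha\,b_1}{(1+\alpha)M}\,T^{1+1/\alpha}\big(1+O(1/T)\big).
\]
Therefore $S^\alpha=T+O(1)$ and $b_1SN/M=1+O(1/T)$. Finally, $D_SF_1=p^*_{S^\alpha}$, and Lemma \ref{lem:gain} together with \eqref{speed} shows that $\norm{p^*_{S^\alpha}-p^*_T}_0=O(1/T)$. Since $T$ is of order $t^{\alpha/(1+\alpha)}$, the assertion follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A99} D.~J. Aldous, Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists, Bernoulli 5 (1999), 3--48.
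\bibitem{BGT87} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.
\bibitem{CM11} J.~A. Ca\~nizo and S.~Mischler, Regularity, local behavior and partial uniqueness for self-similar profiles of Smoluchowski's coagulation equation, Rev. Mat. Iberoam. 27 (2011), 803--839.
\bibitem{CT21} J.~A. Ca\~nizo and S.~Throm, The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel, J. Differential Equations 270 (2021), 285--342.
\bibitem{CrT80} M.~G. Crandall and L.~Tartar, Some relations between nonexpansive and order preserving mappings, Proc. Amer. Math. Soc. 78 (1980), 385--390.
\bibitem{EMR05} M.~Escobedo, S.~Mischler and M.~Rodriguez Ricard, On self-similarity and stationary problem for fragmentation and coagulation models, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005), 99--125.
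\bibitem{F} W.~Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol.~I, 3rd ed., Wiley, 1968; Vol.~II, 2nd ed., Wiley, 1971.
\bibitem{FL05} N.~Fournier and Ph.~Lauren\c{c}ot, Existence of self-similar solutions to Smoluchowski's coagulation equation, Comm. Math. Phys. 256 (2005), 589--609.
\bibitem{FK26} E.~Franco and B.~Kepka, Long-time behaviour of rouleau formation models, arXiv:2603.28194.
\bibitem{GM03} Th.~Gallay and A.~Mielke, Convergence results for a coarsening model using global linearization, J. Nonlinear Sci. 13 (2003), 311--346.
\bibitem{GOT82} P.~Greenwood, E.~Omey and J.~L. Teugels, Harmonic renewal measures, Z. Wahrsch. Verw. Gebiete 59 (1982), 391--409.
\bibitem{GLS90} G.~Gripenberg, S.-O. Londen and O.~Staffans, \emph{Volterra Integral and Functional Equations}, Cambridge University Press, 1990.
\bibitem{G86} R.~Gr\"ubel, On harmonic renewal measures, Probab. Theory Related Fields 71 (1986), 393--404.
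\bibitem{HR06} A.~Hammond and F.~Rezakhanlou, Kinetic limit for a system of coagulating planar Brownian particles, J. Stat. Phys. 124 (2006), 997--1040.
\bibitem{HHNV08} R.~Henseler, M.~Herrmann, B.~Niethammer and J.~J.~L. Vel\'azquez, A kinetic model for grain growth, arXiv:0807.3529.
\bibitem{K97} D.~Kandel, Selection of the scaling solution in a cluster coalescence model, Phys. Rev. Lett. 79 (1997), 4238--4241.
\bibitem{L18} Ph.~Lauren\c{c}ot, Uniqueness of mass-conserving self-similar solutions to Smoluchowski's coagulation equation with inverse power law kernels, J. Stat. Phys. 171 (2018), 484--492.
\bibitem{LNV18} Ph.~Lauren\c{c}ot, B.~Niethammer and J.~J.~L. Vel\'azquez, Oscillatory dynamics in Smoluchowski's coagulation equation with diagonal kernel, Kinet. Relat. Models 11 (2018), 933--952.
\bibitem{Le03} F.~Leyvraz, Scaling theory and exactly solved models in the kinetics of irreversible aggregation, Phys. Rep. 383 (2003), 95--212.
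\bibitem{MNP10} G.~Menon, B.~Niethammer and R.~L. Pego, Dynamics and self-similarity in min-driven clustering, Trans. Amer. Math. Soc. 362 (2010), 6591--6618.
\bibitem{MP04} G.~Menon and R.~L. Pego, Approach to self-similarity in Smoluchowski's coagulation equations, Comm. Pure Appl. Math. 57 (2004), 1197--1232.
\bibitem{MP05} G.~Menon and R.~L. Pego, Dynamical scaling in Smoluchowski's coagulation equations: uniform convergence, SIAM J. Math. Anal. 36 (2005), 1629--1651.
\bibitem{NTV16a} B.~Niethammer, S.~Throm and J.~J.~L. Vel\'azquez, Self-similar solutions with fat tails for Smoluchowski's coagulation equation with singular kernels, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1223--1257.
\bibitem{NTV16b} B.~Niethammer, S.~Throm and J.~J.~L. Vel\'azquez, A revised proof of uniqueness of self-similar profiles to Smoluchowski's coagulation equation for kernels close to constant, arXiv:1510.03361.
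\bibitem{N99} J.~R. Norris, Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent, Ann. Appl. Probab. 9 (1999), 78--109.
\bibitem{T21} S.~Throm, Stability and uniqueness of self-similar profiles in $L^1$ spaces for perturbations of the constant kernel in Smoluchowski's coagulation equation, arXiv:1902.10000.
\end{thebibliography}

\end{document}
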